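\documentclass{amsart}
\usepackage{amssymb,mathtools,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\End}{End}
\DeclarePairedDelimiter{\ip}{\langle}{\rangle}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

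\begin{document}
\title[A Harris Theorem for Quantum Scrambling]{A Harris Theorem for Quantum Scrambling, and the Kicked Harper Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A quantum system with a chaotic classical limit is expected to resemble a random matrix soon after the Ehrenfest time, which is exactly when semiclassical approximations fail.
We prove this for smooth Hamiltonians on the torus that are driven by finitely many random parameters per unit time, and whose classical two point motion satisfies Harris conditions.
The $t$-th moments of the propagator converge exponentially to those of a Haar unitary at rate $c/\ln(1+t)$, with $c$ independent of Planck's constant~$\hbar$.
The rate is also at least $c/\abs{\ln\hbar}$ for all $t$ simultaneously.
Thus for fixed~$t$ the propagator is an approximate $t$-design after time $O(\abs{\ln\hbar})$, which is optimal for $t\geq2$, and every initial state evolves into a Gaussian random wave.
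The results apply to the kicked Harper model with random phases, at every kick strength.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main Results}

Let $h_s$ be a smooth Hamiltonian on the phase space $\T^{2d}$ which depends on a few random parameters, drawn afresh at each integer time.
Given a positive integer $N$, set $\hbar=1/(2\pi N)$ and $D=N^d$.
The quantum evolution is the unitary $D\times D$ matrix $U_s$ solving
\begin{equation}\label{e:schrodinger}
 i\hbar\,\partial_sU_s=\Op(h_s)U_s\,,\qquad U_0=I\,,
\end{equation}
where $\Op$ is the Weyl quantization.
Precise definitions are in Section~\ref{s:notation}.
We compare $U_n$ with a Haar distributed unitary through the moment operators
\[
 M_t(n)=\E\bigl[U_n^{\otimes t}\otimes\bar U_n^{\otimes t}\bigr]\,,
 \qquad
 \Pi_t=\int_{\mathrm U(D)}U^{\otimes t}\otimes\bar U^{\otimes t}\,dU\,.
\]
Our main result bounds their difference in operator norm, for all times, under assumptions that only involve the \emph{classical} system.

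\begin{theorem}\label{t:main}
Suppose the Hamiltonian satisfies Assumptions~\ref{a:smooth}--\ref{a:noise}.
There exist $\gamma>0$ and $N_0$ such that for all integers $N\geq N_0$, $t\geq1$ and $n\geq0$,
\begin{equation}\label{e:main}
 \norm{M_t(n)-\Pi_t}\leq2\exp\Bigl(-\frac{\gamma n}{\ln(1+\min\{t,N\})}\Bigr)\,.
\end{equation}
\end{theorem}

\begin{remark}
For each fixed $t$ the rate in~\eqref{e:main} is independent of~$\hbar$.
Taking the supremum over $t$ and using the Peter--Weyl theorem, we also see that the random walk $U_n$ mixes all mean zero functions in $L^2(\mathrm{PU}(D))$ at rate $\gamma/\ln(1+N)$.
This group has dimension $N^{2d}-1$, while the number of random parameters used in one step does not grow with~$N$.
\end{remark}

A random unitary $U$ is an \emph{$\epsilon$-approximate $t$-design} if the channel $\sigma\mapsto\E\,U^{\otimes t}\sigma(U^*)^{\otimes t}$ lies between $1-\epsilon$ and $1+\epsilon$ times the corresponding Haar channel, in the completely positive order.

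\begin{corollary}\label{c:design}
Under the assumptions of Theorem~\ref{t:main}, there is a constant $C$ such that for $N\geq N_0$ and $\epsilon\in(0,1)$, the propagator $U_n$ is an $\epsilon$-approximate $t$-design whenever
\[
 n\geq C\ln(1+\min\{t,N\})\,\bigl(t\ln N+\abs{\ln\epsilon}\bigr)\,.
\]
\end{corollary}

\begin{remark}
For $t\geq2$ the order $\ln N$ cannot be improved.
Indeed, let $\psi$ be a Gaussian wave packet, and $W$ the quantization of a fixed nonconstant Fourier mode.
By Egorov's theorem, $\abs{\ip{U_n\psi,WU_n\psi}}$ tends to $1$ as $N\to\infty$ as long as $n\leq c\ln N$.
For a Haar unitary the mean square of this quantity is $1/(D+1)$.
\end{remark}

Theorem~\ref{t:main} also yields three classical predictions of quantum chaos.
We write $\tau=D^{-1}\tr$ for the normalized trace.

\begin{corollary}\label{c:chaos}
Under the assumptions of Theorem~\ref{t:main} the following hold.
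\begin{enumerate}
\item \emph{(Mixing for all times.)} If $N\geq N_0$, and $A,B$ are traceless matrices with $\tau(A^*A)=\tau(B^*B)=1$, then for every $n\geq0$,
\[
 \Bigl|\E\abs{\tau(A^*U_n^*BU_n)}^2-\frac1{D^2-1}\Bigr|\leq2e^{-\gamma n/2}\,.
\]
\item \emph{(Random waves.)} Let $\psi_N\in\mathbb C^D$ be arbitrary unit vectors, and suppose $n/\ln N\to\infty$ as $N\to\infty$.
Then the empirical distribution of the $D$ entries of $\sqrt D\,U_n\psi_N$ converges weakly, in probability, to the standard complex Gaussian law.
\item \emph{(Spectral form factor.)} For $N\geq N_0$ and $m\geq1$,
\[
 \bigl|\E\abs{\tr (U_n)^m}^2-\min\{m,D\}\bigr|\leq2D^{2m}\exp\Bigl(-\frac{\gamma n}{\ln(1+\min\{m,N\})}\Bigr)\,.
\]
\end{enumerate}
\end{corollary}

Our example is the kicked Harper model~\cite{LKFA90} with random phases.
Its classical limit is Pierrehumbert's flow of alternating shears~\cite{Pie94}.

\begin{corollary}\label{c:harper}
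Let $d=1$, let $\hat x$ be multiplication by $j/N$ on $\ell^2(\Z_N)$, and let $\hat y$ be multiplication by $j/N$ in the discrete Fourier basis.
Fix any $\alpha>0$, and let $U_n$ be a product of $n$ independent copies of
\begin{equation}\label{e:harper}
 \exp\bigl(-iN\alpha\cos2\pi(\hat x-\xi_2)\bigr)\exp\bigl(iN\alpha\cos2\pi(\hat y-\xi_1)\bigr)\,,
\end{equation}
where $(\xi_1,\xi_2)$ is uniformly distributed on $(0,1)^2$.
Then the conclusions of Theorem~\ref{t:main} and Corollaries~\ref{c:design} and~\ref{c:chaos} hold.
\end{corollary}

\subsection{Motivation and Literature Review}

A chaotic flow stretches a wave packet across phase space in a time of order $\abs{\ln\hbar}$, called the Ehrenfest time.
After this the packet interferes with itself, and the classical motion no longer describes it.
Since the work of Berry~\cite{Ber77}, Berry, Balazs, Tabor and Voros~\cite{BBTV79}, and Bohigas, Giannoni and Schmit~\cite{BGS84}, the accepted picture has been that random waves and random matrices take over.
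Deducing this picture from classical chaos is a basic open problem.
It requires control of the limits $\hbar\to0$ and $n\to\infty$ together (see the discussion in~\cite{Fau07}).
Unitary designs give a precise way to say that a propagator resembles a random matrix, and for driven systems the problem takes the following form.

\begin{question}\label{q:main}
Consider a chaotic Hamiltonian flow driven by a fixed number of random parameters per unit time.
Do the moments of its quantum propagator converge to the Haar moments, at a rate that stays positive as $\hbar\to0$?
In particular, does the propagator become a $t$-design in time $O(\abs{\ln\hbar})$?
\end{question}

Theorem~\ref{t:main} answers this affirmatively on the torus, with chaos expressed by Harris conditions.
We know of no earlier answer for any smooth Hamiltonian flow, even for $t=2$.
Numerical evidence for a driven Harper model was given by Quillen and Miakhel~\cite{QM25}.

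On the semiclassical side, Schubert~\cite{Sch05} proved equidistribution of Lagrangian states up to logarithmic times, and Eswarathasan and Rivi\`ere~\cite{ER17} treated more general states under a small random perturbation.
Ingremeau and Vogel~\cite{IV23} proved that suitable Lagrangian states on negatively curved manifolds evolve into random waves.
They work at times $o(\abs{\ln\hbar})$, with a small time independent perturbation that has a number of random parameters growing like a power of $1/\hbar$.
Fannjiang, Nonnenmacher and Wo{\l}owski~\cite{FNW06} obtained logarithmic relaxation times for quantized Anosov maps with decoherence.
For nonlinear maps they need the noise to be strong enough that relaxation precedes the Ehrenfest time.

In quantum information theory, designs are built from random circuits~\cite{EWSLC03,BHH16,HLT24}, for which constant spectral gaps are now available~\cite{BH26}, or from random Hamiltonians acting on many qubits~\cite{NHKW17}.
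Other constructions start from Hamiltonians that are already taken to be quantum chaotic~\cite{SZ26,ZZS26}.
The closest result to ours is that of Sepehri~\cite{Sep26}, who shows that the quantum baker map, alternated with random diagonal unitaries, becomes a $2$-design in time $\Theta(\ln N)$.
There each step uses $N$ independent uniform phases, so the noise acts directly at the quantum scale and has no classical limit.
In Theorem~\ref{t:main} the noise is macroscopic, and randomness reaches the quantum scale through the classical stretching.

Our starting point is an idea of Cooperman, Iyer and Son~\cite{CIS24}, who studied advection and diffusion by random flows (see also~\cite{BBPS21,BCZG23}).
Exponential mixing concerns infinite times, and one cannot perturb it directly.
They observed that the Harris conditions for the two point chain concern bounded times, and survive the addition of a small diffusivity.
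In particular, the Lyapunov function $\dist(z,w)^{-p}$ continues to push pairs of particles apart.

We use the same principle with $\hbar$ in place of the diffusivity.
A matrix is a function of two points, and conjugation by $U_n$ plays the role of the two point chain.
We show that the quantization of $\dist(z,w)^{-p}$ is a Lyapunov function for this evolution, uniformly in~$\hbar$.
The estimate is modeled on the classical negative regularity bounds of Bedrossian, Flynn and Punshon-Smith~\cite{BFPS24} (see also~\cite{DD25,ACF26}), and uses Egorov's theorem only for bounded times.
Unitary dynamics has no small sets, so the rest of the argument is different.
A change of size $\hbar$ in the random parameters changes quantum phases by order one, and this forces an almost invariant tensor to satisfy a linear constraint.
The Lyapunov function shows that the constraint is impossible for tensors of bounded order.
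A Casimir computation, in the spirit of Haah, Liu and Tan~\cite{HLT24}, then takes us from order four to all orders.

The independence of successive steps is essential here, and we prove nothing about autonomous or time periodic systems.
The constant $\gamma$ comes from a compactness argument and is not explicit.
We do not know whether the logarithm in~\eqref{e:main} can be removed.

\subsection*{Plan of this paper}
Section~\ref{s:notation} contains the definitions and assumptions.
In Section~\ref{s:proof} we reduce Theorem~\ref{t:main} to three lemmas, and derive Corollaries~\ref{c:design} and~\ref{c:chaos}.
The Lyapunov function is treated in Section~\ref{s:lyapunov}.
Section~\ref{s:almost} collects two properties of almost invariant vectors, which give the remaining two lemmas in Sections~\ref{s:bounded} and~\ref{s:all}.
The Harper model is treated in Section~\ref{s:harper}.

\section{Notation and Preliminaries}\label{s:notation}

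Constants $c,C>0$ may change from line to line.
They never depend on $N$, on the realization of the noise, or (unless indicated) on the representation being considered.
Throughout, $N$ is sufficiently large.

\subsection{The random flow and the Harris conditions}

Write $z=(x,y)\in\T^{2d}=\R^{2d}/\Z^{2d}$ and $J(x,y)=(y,-x)$.
The velocity field of a Hamiltonian $f$ is $u_f=J\nabla f$.
Let $\mathscr M$ be an open subset of a Euclidean space, and $h\colon\mathscr M\times\T^{2d}\times[0,1]\to\R$.
For $\xi\in\mathscr M$, let $\varphi(\xi)$ be the time one map of $h(\xi,\cdot,\cdot)$.
Let $\omega_0,\omega_1,\dots$ be i.i.d.\ in $\mathscr M$, and put $h_s=h(\omega_n,\cdot,s-n)$ for $s\in[n,n+1)$.
We denote the flow of $h_s$ by $\varphi_s$.

\begin{assumption}\label{a:smooth}
The time interval $[0,1]$ can be divided into finitely many intervals, on each of which $h$ is smooth with bounded derivatives of every order.
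\end{assumption}

The two point chains of the maps and of their inverses are given by
\[
 PF(z,w)=\E F\bigl(\varphi(\omega_0)z,\varphi(\omega_0)w\bigr)\,,\qquad
 \check PF(z,w)=\E F\bigl(\varphi(\omega_0)^{-1}z,\varphi(\omega_0)^{-1}w\bigr)\,.
\]
Both preserve Lebesgue measure.
Harris's theorem~\cite{HM11} derives geometric ergodicity from a Lyapunov function and a small set, and all we need is its conclusion.

\begin{assumption}\label{a:harris}
There exist $p_0\in(0,1)$ and $C_0,\gamma_0>0$ with the following property.
Let $V(z,w)=\dist(z,w)^{-p_0}$.
For every measurable $F$ with $\abs F\leq V$, every $n\geq0$ and all $z\neq w$,
\begin{equation}\label{e:harris}
 \Bigl|P^nF(z,w)-\int F\Bigr|\leq C_0e^{-\gamma_0n}V(z,w)\,,
\end{equation}
and the same holds for $\check P$.
\end{assumption}

The bound~\eqref{e:harris} follows from the Harris conditions of~\cite{CIS24}, and checkable criteria for these are given in~\cite{BCZG23}.
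By H\"older's inequality the exponent $p_0$ can always be decreased, so there is no loss in using one exponent for both chains.
Our last assumption asks for some continuous randomness.

\begin{assumption}\label{a:noise}
There is an open ball $\cO\subset\mathscr M$ on which the law of $\omega_0$ dominates a positive multiple of Lebesgue measure, and on which $\xi\mapsto\varphi(\xi)$ is not constant.
\end{assumption}

\subsection{Quantization}

We use the standard quantization of the torus~\cite{BDB96,FNW06}.
Let $\cH=\ell^2(\Z_N^d)$.
For $k=(k',k'')\in\Z^{2d}$ set $e_k(z)=e^{2\pi ik\cdot z}$, and
\[
 W_k\psi(j)=e^{\pi ik'\cdot k''/N}e^{2\pi ik'\cdot j/N}\psi(j+k'')\,,\qquad
 \Op(f)=\sum_{k\in\Z^{2d}}\hat f(k)W_k\,.
\]
With $k\wedge m=Jk\cdot m$, these unitaries satisfy
\begin{equation}\label{e:weyl}
 W_k^*=W_{-k}\,,\qquad W_kW_m=e^{\pi ik\wedge m/N}W_{k+m}\,,\qquad W_{k+Nm}=\pm W_k\,.
\end{equation}
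We equip $\End(\cH)$ with the inner product $\ip{A,B}=\tau(A^*B)$ and the norm $\abs A$ it defines.
The matrices $W_k$, $k\in\Z_N^{2d}$, form an orthonormal basis.
Operator norms and norms of vectors are written $\norm\cdot$.

Let $U(\xi)$ be the time one propagator of $h(\xi,\cdot,\cdot)$, so that $U_n=U(\omega_{n-1})\cdots U(\omega_0)$.
The reversed Hamiltonian $-h(\xi,z,1-s)$ has time one map $\varphi(\xi)^{-1}$ and propagator $U(\xi)^*$, and satisfies our assumptions too.

For smooth $f$ and $g$ we have $\Op(f)^*=\Op(\bar f)$, $\norm{\Op(f)}\leq\sum_k\abs{\hat f(k)}$, and
\begin{gather}
 \Op(f)\Op(g)=\Op(fg)+O(N^{-1})\,,\qquad\tau(\Op(f))=\int f+O(N^{-1})\,,\label{e:product}\\
 U_s^*\Op(f)U_s=\Op(f\circ\varphi_s)+O(N^{-1})\,.\label{e:egorov}
\end{gather}
The errors are in operator norm, and depend only on finitely many derivatives of $f,g$, and on an upper bound for $s$.
Indeed, \eqref{e:weyl} gives~\eqref{e:product} and $\frac i\hbar[\Op(g),\Op(f)]=\Op(u_g\cdot\nabla f)+O(N^{-2})$, and Egorov's theorem~\eqref{e:egorov} follows by Duhamel's formula.

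\subsection{Tensor representations}\label{s:tensors}

Let $\bar\cH$ be a copy of $\cH$ on which $U$ acts by $\bar U$, and let $\cH^{a,b}=\cH^{\otimes a}\otimes\bar\cH^{\otimes b}$.
We write $\rho$ for the action of $\mathrm U(D)$ on any such space, and $d\rho$ for its derivative, normalized so that $\rho(e^{iB})=e^{i\,d\rho(B)}$.
We identify $\cH^{1,1}$ with $\End(\cH)$, where $\rho(U)A=UAU^*$.
The \emph{traceless tensors} $\cT^{a,b}\subset\cH^{a,b}$ are those annihilated by every contraction of an $\cH$ factor with an $\bar\cH$ factor.

We use the following classical fact~\cite{Koi89}.
The irreducible components of $\cT^{a,b}$ are exactly those whose highest weight $\lambda\in\Z^D$ has positive entries adding up to $a$, and negative entries adding up to $-b$.
If $D\geq a+b$, such a $\lambda$ dominates $(1^a,0,\dots,0,(-1)^b)$, so all permutations of this vector are weights.
Hence
\begin{equation}\label{e:dimension}
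 \text{every nonzero subrepresentation of }\cT^{a,b}\text{ has dimension at least }\binom D{a+b}\,.
\end{equation}

Call a highest weight $\lambda$ \emph{balanced} if $\sum\lambda_i=0$, and define its \emph{size} to be $r=\frac12\sum\abs{\lambda_i}$.
The corresponding irreducible representation $\rho_\lambda$ embeds in $\cT^{r,r}$.
Every irreducible component of $\cH^{t,t}$ is balanced, of size at most $t$.

\section{Proof of Theorem~\ref{t:main}}\label{s:proof}

The first lemma says that the Lyapunov function survives quantization.
For $\zeta\in\R^{2d}$ let $\ip\zeta=(1+\dist(\zeta,N\Z^{2d})^2)^{1/2}$.
If $g$ is a function on $\Z_N^{2d}$, let $g(K)$ be the operator on $\End(\cH)$ that multiplies $W_k$ by $g(k)$.
The matrix $W_k$ translates phase space by the distance $\dist(k,N\Z^{2d})/N$, so
\[
 \hat V=N^p\ip K^{-p}
\]
quantizes the function $\dist(z,w)^{-p}$, truncated at distance $\hbar$.

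\begin{lemma}[An $\hbar$-independent Lyapunov function]\label{l:lyapunov}
There exist $p\in(0,1)$ and arbitrarily large integers $\ell$ with the following property.
For some constant $K_\ell$, all large $N$ and all traceless $A$,
\begin{equation}\label{e:drift}
 \E\ip{A',\hat VA'}\leq\tfrac12\ip{A,\hat VA}+K_\ell\abs A^2
\end{equation}
holds both for $A'=U_\ell AU_\ell^*$ and for $A'=U_\ell^*AU_\ell$.
\end{lemma}

Fix such an $\ell$ with $C_0e^{-\gamma_0\ell}\leq1/2$.
For a balanced highest weight $\lambda$ define
\[
 \epsilon(\lambda)=1-\norm{\E\rho_\lambda(U_\ell)}^2\,.
\]
The other two lemmas bound this gap from below.

\begin{lemma}[Representations of bounded size]\label{l:bounded}
For every $r\geq1$ there exist $\delta_r>0$ and $N_r$ such that $\epsilon(\lambda)\geq\delta_r$ whenever $N\geq N_r$ and $\lambda$ has size $r$.
\end{lemma}

\begin{lemma}[All representations]\label{l:all}
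There exist $c>0$ and $N_0$ such that for $N\geq N_0$, and every balanced $\lambda$ of size $r\geq1$,
\[
 \epsilon(\lambda)\geq\frac c{\ln(1+\min\{r,D\})}\,.
\]
\end{lemma}

Granting these lemmas, the results of the introduction are short.

\begin{proof}[Proof of Theorem~\ref{t:main}]
The operator $M_t(n)-\Pi_t$ vanishes on invariant vectors.
On a nontrivial irreducible component of $\cH^{t,t}$ it equals $(\E\rho_\lambda(U_1))^n$, which has norm at most
\[
 (1-\epsilon(\lambda))^{\lfloor n/\ell\rfloor/2}\leq2e^{-\epsilon(\lambda)n/(2\ell)}\,.
\]
Now use Lemma~\ref{l:all} and $\ln(1+\min\{r,D\})\leq d\ln(1+\min\{t,N\})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:design}]
By~\cite[Lemma 4]{BHH16}, $U_n$ is an $\epsilon$-approximate $t$-design as soon as $D^{2t}\norm{M_t(n)-\Pi_t}\leq\epsilon$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:chaos}]
The quantity $\abs{\tau(A^*U^*BU)}^2$ is a matrix coefficient of $\cH^{2,2}$ between unit vectors.
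Its Haar average is $1/(D^2-1)$ by Schur orthogonality.
Since $\ln3<2$, this proves~(1).

Next, every monomial of degree $t$ in $U$ and degree $t$ in $\bar U$ is an entry of $U^{\otimes t}\otimes\bar U^{\otimes t}$.
The function $\abs{\tr U^m}^2$ is a sum of $D^{2m}$ such monomials with $t=m$, and its Haar average is $\min\{m,D\}$ (see~\cite{DE01}).
This proves~(3).

For~(2), let $Z_j$ be the entries of $\sqrt D\,U\psi_N$.
Fix integers $a,b\geq0$, and set
\[
 Y(U)=\Bigl|\frac1D\sum_jZ_j^a\bar Z_j^b-a!\,\delta_{ab}\Bigr|^2\,.
\]
This is a combination of monomials as above with $t\leq a+b$, and the absolute values of the coefficients add up to at most a fixed power of $N$.
Thus $\E Y(U_n)-\int Y\,dU\to0$.
Under Haar measure $U\psi_N$ is a normalized Gaussian vector, so $\int Y\,dU\to0$ by the law of large numbers and the boundedness of the moments of $Z_j$.
Hence all moments of the empirical distribution converge in probability to the Gaussian moments, and these determine the Gaussian law.
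\end{proof}

\section{An $\hbar$-independent Lyapunov function (Lemma~\ref{l:lyapunov})}\label{s:lyapunov}

Let $\Lambda=\sup\norm{\nabla_z^2h}$, so that $\norm{D\varphi_s}\leq e^{\Lambda s}$, and choose
\[
 p=\min\Bigl\{p_0,\frac{\gamma_0}{4\Lambda+2\gamma_0}\Bigr\}\,.
\]
We write $A_s=U_sAU_s^*$ and $\cN(A)=\ip{A,\ip K^{-p}A}$, and we represent each $k\in\Z_N^{2d}$ by a vector of least length.
The proof splits into a high frequency estimate, which comes from stretching, and a low frequency estimate, which comes from mixing.

\begin{lemma}\label{l:high}
There exist $n_1$, $R$ and $C$ such that for all $A$,
\[
 \E\cN(A_{n_1})\leq\tfrac34\cN(A)+C\sum_{\abs k\leq R}\abs{\ip{W_k,A}}^2+CN^{-p}\abs A^2\,.
\]
\end{lemma}

\begin{lemma}\label{l:low}
For every nonzero $k\in\Z^{2d}$, every $n\geq0$ and all $A$,
\[
 \E\abs{\ip{W_k,A_n}}^2\leq C_ke^{-\gamma_0n/2}\cN(A)+C_{k,n}N^{-2}\abs A^2\,.
\]
\end{lemma}

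\begin{proof}[Proof of Lemma~\ref{l:lyapunov}]
Let $A$ be traceless, and $x_j=\E\cN(A_{jn_1})$.
Note that $\abs{A_n}=\abs A$ and $\ip{W_0,A_n}=0$.
Conditioning on the first $jn_1$ steps and applying the two lemmas gives
\[
 x_{j+1}\leq\tfrac34x_j+Ce^{-\gamma_0jn_1/2}x_0+C_jN^{-p}\abs A^2\,.
\]
Therefore $x_j\leq\frac12x_0+C'_jN^{-p}\abs A^2$ for all $j\geq j_0$, where $j_0$ is independent of $N$.
Multiplying by $N^p$ gives the first case of~\eqref{e:drift} with $\ell=jn_1$.
The matrix $U_\ell^*$ has the law of the propagator of the reversed Hamiltonian at time $\ell$, so the second case follows in the same way.
We take $\ell$ to be a large multiple of both values of $n_1$.
\end{proof}

\subsection*{A symbol calculus near the diagonal}

For $m\in\Z^{2d}$ define $L_mA=W_mA$.
By~\eqref{e:weyl},
\begin{equation}\label{e:L}
 L_m^*=L_{-m}\,,\qquad L_mL_j=e^{\pi im\wedge j/N}L_{m+j}\,,\qquad g(K)L_m=L_mg(K+m)\,.
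\end{equation}
For real $f$, the operator $\cL_f=\frac i\hbar[\Op(f),\cdot\,]$ is skew adjoint, and $\partial_sA_s=-\cL_{h_s}A_s$.
Again by~\eqref{e:weyl},
\[
 \cL_f=\sum_m\hat f(m)L_mb_m(K)\,,\qquad b_m(k)=2\pi iN\bigl(1-e^{-2\pi im\wedge k/N}\bigr)\,.
\]
For $k\in\Z_N^{2d}$ and $m,j\in\Z^{2d}$, Taylor's theorem gives $\abs{b_m(k)}\leq C\abs m\ip k$ and
\begin{equation}\label{e:b}
\begin{gathered}
 b_m(k)=-4\pi^2m\wedge k+O\bigl(\abs m^2\ip k^2/N\bigr)\,,\\
 b_m(k+j)-b_m(k)=-4\pi^2m\wedge j+O\bigl(\abs m^2(1+\abs j)^2\ip k/N\bigr)\,.
\end{gathered}
\end{equation}

Errors will be measured with the weight
\[
 q(k)=\ip k^{-1-p}+N^{-p}\,,\qquad\cQ(A)=\ip{A,q(K)A}\,.
\]
Since $\ip k\leq CN$, we have
\begin{equation}\label{e:q}
 N^{-1}\ip k^{1-p}\leq Cq(k)\,,\qquad\text{and}\qquad\ip k^{-p}\leq Cq(k)\ \text{ if }\abs k\leq1\text{ or }\abs k\geq N/8\,.
\end{equation}
For operators $S,S'$ on $\End(\cH)$, write $S\approx S'$ if $\abs{\ip{A,(S-S')A}}\leq C\cQ(A)$ for all $A$.
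The ratio of $\ip{\zeta+m}$ and $\ip\zeta$, in either order, is at most $1+\abs m$.
By Cauchy--Schwarz, $\abs g\leq q$ therefore implies $\abs{\ip{A,L_mg(K)A}}\leq(1+\abs m)\cQ(A)$.
So in a sum of terms $L_{m\pm j}\,g_{m,j}(K)$, we may discard any part of $g_{m,j}$ that is bounded by $q$ times a rapidly decreasing function of $(m,j)$.

For instance, $[\cL_f,q(K)]=\sum_m\hat f(m)L_mb_m(K)(q(K)-q(K+m))\approx0$, because $\abs{q(k)-q(k+m)}\leq C(1+\abs m)^4\ip k^{-2-p}$.
Gr\"onwall's inequality then gives
\begin{equation}\label{e:gronwall}
 \cQ(A_s)\leq e^{Cs}\cQ(A)\,.
\end{equation}

A \emph{symbol of degree $-\kappa$} is a smooth function $a(z,\zeta)$ on $\T^{2d}\times(\R^{2d}\setminus\{0\})$ that is homogeneous of degree $-\kappa$ in $\zeta$.
Fix a smooth $\chi\colon\R^{2d}\to[0,1]$ supported in the open unit ball and equal to $1$ for $\abs\zeta\leq1/2$.
Put $\chi_N(\zeta)=(1-\chi(\zeta))\chi(4\zeta/N)$.
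Let $a_j(\zeta)$ be the Fourier coefficients of $a$ in $z$, and let $\tilde a_j$ be the $N$-periodic extension of $\chi_Na_j$.
Uniformly in $N$, for every $M$ and every multi-index $\beta$,
\begin{equation}\label{e:symbol}
 \abs{\partial^\beta\tilde a_j(\zeta)}\leq C_{\beta,M}(1+\abs j)^{-M}\ip\zeta^{-\kappa-\abs\beta}\,.
\end{equation}
Define $Q(a)=\sum_jL_j\tilde a_j(K)$, and let
\[
 \mathbf u_f=u_f\cdot\nabla_z-\nabla_z(u_f\cdot\zeta)\cdot\nabla_\zeta
\]
be the cotangent lift of $u_f$.

\begin{lemma}\label{l:calculus}
Let $f$ be smooth, $a$ a symbol of degree $-p$, and $g$ a real symbol of degree $-p/2$.
Then
\[
 Q(\abs\zeta^{-p})\approx\ip K^{-p}\,,\qquad Q(g)^*Q(g)\approx Q(g^2)\,,\qquad[\cL_f,Q(a)]\approx Q(\mathbf u_fa)\,.
\]
The constants depend on finitely many derivatives of $f$, and of $a$ and $g$ on $\abs\zeta=1$.
\end{lemma}

\begin{proof}
The first statement follows from~\eqref{e:q}, since $\abs k^{-p}-\ip k^{-p}=O(\ip k^{-2-p})$ when $1\leq\abs k\leq N/8$.
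For the second, \eqref{e:L} gives
\[
 Q(g)^*Q(g)=\sum_{m,j}e^{-\pi im\wedge j/N}L_{j-m}\,\tilde g_{-m}(K+j-m)\,\tilde g_j(K)\,.
\]
Up to rapidly decreasing factors, removing the phase costs $N^{-1}\ip k^{-p}$, and removing the shift costs $\ip k^{-1-p}$.
Replacing $\chi_N^2$ by $\chi_N$ costs $q(k)$, by~\eqref{e:q}.
What remains is $Q(g^2)$.

For the third statement, \eqref{e:L} gives $[\cL_f,Q(a)]=\sum_{m,j}\hat f(m)L_{m+j}\,g_{m,j}(K)$ with
\[
 g_{m,j}(k)=e^{\pi im\wedge j/N}b_m(k+j)\tilde a_j(k)-e^{-\pi im\wedge j/N}b_m(k)\tilde a_j(k+m)\,.
\]
In the following steps each error carries a factor that is polynomial in $m$ and rapidly decreasing in $j$.
Removing the phases costs $N^{-1}\ip k^{1-p}$, and leaves
\[
 \bigl(b_m(k+j)-b_m(k)\bigr)\tilde a_j(k)-b_m(k)\bigl(\tilde a_j(k+m)-\tilde a_j(k)\bigr)\,.
\]
By~\eqref{e:symbol}, replacing the last difference with $m\cdot\nabla\tilde a_j(k)$ costs $\ip k^{-1-p}$.
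Inserting~\eqref{e:b} costs $N^{-1}\ip k^{1-p}$.
The term in which the gradient falls on $\chi_N$ is of size $\ip k^{-p}$, and vanishes for $1<\abs k<N/8$.
By~\eqref{e:q} all these errors may be discarded.
We are left with
\[
 -4\pi^2\chi_N(k)\bigl((m\wedge j)\,a_j(k)-(m\wedge k)\,m\cdot\nabla a_j(k)\bigr)\,.
\]
Since $u_{e_m}=2\pi i\,e_mJm$, this is $\chi_N$ times the coefficient of $e_{m+j}$ in $\mathbf u_{e_m}(e_ja_j)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:high}]
Apply~\eqref{e:harris} with $F=V$, divide by $V(z,w)$, and let $w\to z$ along a line.
This gives $\E\abs{D\varphi_n(z)\zeta}^{-p_0}\leq C_0e^{-\gamma_0n}\abs\zeta^{-p_0}$ for all $z$ and all $\zeta\neq0$.
As $D\varphi_n$ is symplectic, $\abs{D\varphi_n^{-T}\zeta}=\abs{D\varphi_nJ\zeta}$.
By Jensen's inequality we can thus choose $n_1$ so that
\[
 \bar a(z,\zeta):=\E\abs{D\varphi_{n_1}(z)^{-T}\zeta}^{-p}\leq\tfrac14\abs\zeta^{-p}\,.
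\]

The flow of $\mathbf u_{h_s}$ is $\Phi_s(z,\zeta)=(\varphi_s(z),D\varphi_s(z)^{-T}\zeta)$.
For $s\in[0,n_1]$ let $a^s$ be the composition of $\abs\zeta^{-p}$ with $\Phi_{n_1}\circ\Phi_s^{-1}$.
These symbols have degree $-p$, their derivatives are bounded uniformly in the noise, and $\partial_sa^s+\mathbf u_{h_s}a^s=0$.
By Lemma~\ref{l:calculus} and~\eqref{e:gronwall},
\[
 \Bigl|\frac d{ds}\ip{A_s,Q(a^s)A_s}\Bigr|
 =\bigl|\ip{A_s,\bigl([\cL_{h_s},Q(a^s)]-Q(\mathbf u_{h_s}a^s)\bigr)A_s}\bigr|\leq C\cQ(A)\,.
\]
Integrating in $s$ and taking expectations, we get
\[
 \E\cN(A_{n_1})=\ip{A,Q(\bar a)A}+O(\cQ(A))\,.
\]
The function $g=(\frac12\abs\zeta^{-p}-\bar a)^{1/2}$ is a real symbol of degree $-p/2$.
Using Lemma~\ref{l:calculus} again,
\[
 \E\cN(A_{n_1})\leq\tfrac12\cN(A)-\abs{Q(g)A}^2+C\cQ(A)\,.
\]
To finish, choose $R$ so that $C\ip k^{-1-p}\leq\frac14\ip k^{-p}$ for $\abs k>R$.
\end{proof}

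\begin{proof}[Proof of Lemma~\ref{l:low}]
Let $f=\sum_{m\in\Z_N^{2d}}\ip{W_m,A}e_m$.
By~\eqref{e:egorov}, and the decay of the Fourier coefficients of $e_k\circ\varphi_n$,
\[
 \ip{W_k,A_n}=\ip{U_n^*W_kU_n,A}=I_n(f)+O_{k,n}(N^{-1})\abs A\,,\qquad I_n(f):=\int\overline{e_k\circ\varphi_n}\,f\,.
\]
We have two bounds on $I_n$, valid for any $g\in L^2$.
First, $V$ is integrable in each variable separately, so~\eqref{e:harris} and Schur's test give
\[
 \E\abs{I_n(g)}^2=\iint g(z)\bar g(w)\,P^n(\bar e_k\otimes e_k)(z,w)\,dz\,dw\leq Ce^{-\gamma_0n}\norm g_{L^2}^2\,.
\]
Second, $\abs{I_n(g)}\leq\norm{e_k\circ\varphi_n}_{H^1}\norm g_{H^{-1}}\leq C_ke^{\Lambda n}\norm g_{H^{-1}}$.
Let $R_n=e^{(2\Lambda+\gamma_0)n}$.
Apply the first bound to the modes of $f$ with $\ip m\leq R_n$, and the second to the others.
This yields
\[
 \E\abs{I_n(f)}^2\leq C_k\bigl(e^{-\gamma_0n}R_n^p+e^{2\Lambda n}R_n^{p-2}\bigr)\cN(A)\leq C_ke^{-\gamma_0n/2}\cN(A)\,,
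\]
by the choice of $p$.
\end{proof}

\section{Almost invariant vectors}\label{s:almost}

Let $(U'_\ell,\varphi'_\ell)$ be an independent copy of $(U_\ell,\varphi_\ell)$, and set
\[
 G=(U'_\ell)^*U_\ell\,,\qquad\Theta=(\varphi'_\ell)^{-1}\circ\varphi_\ell\,.
\]
Fix a balanced $\lambda$ of size $r\geq1$, realize $\rho_\lambda$ inside $\cT^{r,r}$, and write $\epsilon=\epsilon(\lambda)$ and $M=\E\rho_\lambda(U_1)$.
The operator $\E\rho_\lambda(G)=(M^\ell)^*M^\ell$ is nonnegative, and its largest eigenvalue is $1-\epsilon$.
Let $v$ be a corresponding unit eigenvector.
Let $v_n=\rho(G_n)v$, where $G_n$ is a product of $n$ independent copies of $G$.
Then
\begin{equation}\label{e:near}
 \E\norm{v_n-v}^2=2-2(1-\epsilon)^n\leq2n\epsilon\,.
\end{equation}

For a set $I$ of tensor factors, let $\sigma_I$ be the partial trace of $vv^*$ over the other factors.
It is a nonnegative operator of trace one on some $\cH^{a,b}$.
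Any contraction within $I$ annihilates $v$, so the range of $\sigma_I$ lies in $\cT^{a,b}$.
Define $\Psi\sigma=\E\,\rho(G)\sigma\rho(G)^*$.

\begin{lemma}\label{l:kato}
For every $I$ we have the operator inequality $(1-\epsilon)^2\sigma_I\leq\Psi\sigma_I$.
\end{lemma}

\begin{proof}
For every vector $w$,
\[
 (1-\epsilon)^2\abs{\ip{w,v}}^2=\abs{\E\ip{w,\rho(G)v}}^2\leq\E\abs{\ip{w,\rho(G)v}}^2\,.
\]
So $(1-\epsilon)^2vv^*\leq\Psi(vv^*)$.
Partial traces preserve order and commute with $\Psi$.
\end{proof}

Next we use the continuous noise.
By Assumption~\ref{a:noise}, after relabeling coordinates, there is $\xi_*\in\cO$ at which $\partial_{\xi_1}\varphi(\xi)$ is not identically zero.
Let $\varphi^\xi_s$ and $U^\xi_s$ be the flow and the propagator of $h(\xi,\cdot,\cdot)$, and let $f_\xi$ be the mean zero part of
\[
 \int_0^1(\partial_{\xi_1}h)(\xi,\varphi^\xi_s(\cdot),s)\,ds\,.
\]
Variation of constants gives $\partial_{\xi_1}\varphi(\xi)=D\varphi(\xi)\,u_{f_\xi}$, and so $f_{\xi_*}\neq0$.
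Choose $c_0>0$ and a closed ball $\cO'\subset\cO$ around $\xi_*$ on which $\int f_\xi^2\geq2c_0$.
Let $B_\xi$ be the traceless part of the Hermitian matrix
\[
 i\hbar\,U(\xi)^*\partial_{\xi_1}U(\xi)=\int_0^1(U^\xi_s)^*\Op\bigl(\partial_{\xi_1}h(\xi,\cdot,s)\bigr)U^\xi_s\,ds\,.
\]
By~\eqref{e:product} and~\eqref{e:egorov}, uniformly for $\xi\in\cO'$ and large $N$,
\begin{equation}\label{e:B}
 B_\xi=\Op(f_\xi)+O(N^{-1})\,,\qquad\norm{B_\xi}\leq C\,,\qquad\tau(B_\xi^2)\geq c_0\,.
\end{equation}
The operator $d\rho(B_\xi)$ is a sum of $2r$ terms.
It has one copy of $B_\xi$ on each factor $\cH$, and one copy of $-\bar B_\xi$ on each factor $\bar\cH$.

\begin{lemma}\label{l:phase}
For every $\theta\in(0,1]$ there is $\xi\in\cO'$ such that $X=d\rho(B_\xi)$ satisfies, for all $n\geq0$,
\begin{equation}\label{e:phase}
 \theta^2\,\E\ip{v_n,X^2v_n}-\theta^4\,\E\ip{v_n,X^4v_n}\leq C\bigl((n+1)\epsilon+r^2\theta^4\bigr)\,.
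\end{equation}
\end{lemma}

\begin{proof}
Since $\norm{Mv}^2\geq\norm{M^\ell v}^2=1-\epsilon$, we have $\E\norm{\rho(U(\omega_0))v-Mv}^2\leq\epsilon$.
Let $\xi'$ be obtained from $\xi$ by adding $\hbar\theta$ to the first coordinate.
For large $N$ we have $\xi'\in\cO$ whenever $\xi\in\cO'$.
Assumption~\ref{a:noise} then gives
\[
 \int_{\cO'}\norm{\rho(U(\xi'))v-\rho(U(\xi))v}^2\,d\xi\leq C\epsilon\,.
\]
Choose $\xi$ at which the integrand is at most its average.
Duhamel's formula gives $\norm{\partial_{\xi_1}^2U}\leq C\hbar^{-2}$.
Hence $U(\xi)^*U(\xi')$ is within $C\theta^2$ of a scalar phase times $e^{-i\theta B_\xi}$.
Scalar phases act trivially on $\cH^{r,r}$, and $\norm{\rho(U)-\rho(U')}\leq2r\norm{U-U'}$ for unitaries $U,U'$.
Therefore
\[
 \norm{e^{-i\theta X}v-v}^2\leq C(\epsilon+r^2\theta^4)\,.
\]
By~\eqref{e:near}, $\E\norm{e^{-i\theta X}v_n-v_n}^2$ is bounded by the right side of~\eqref{e:phase}.
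It remains to apply the inequality $\abs{e^{-ix}-1}^2\geq x^2-x^4$ to the spectrum of $\theta X$.
\end{proof}

\section{Representations of bounded size (Lemma~\ref{l:bounded})}\label{s:bounded}

Lemma~\ref{l:phase} says that the $r$ factors $\cH$ nearly cancel the $r$ factors $\bar\cH$.
We now show that this is impossible, because the Lyapunov function keeps the corresponding particles apart.

\begin{proof}[Proof of Lemma~\ref{l:bounded}]
Suppose not.
Then along a sequence $N\to\infty$ there are weights of size $r$ with $\epsilon\to0$.
Let $v$ be the corresponding vectors from Section~\ref{s:almost}.

\emph{Step 1: Limit measures.}
On $\bar\cH$ we quantize $f$ by $\overline{\Op(\bar f)}$, which also satisfies~\eqref{e:product} and~\eqref{e:egorov}, with $\bar U_s$ in place of $U_s$.
For a pair $I$ of factors and a smooth $F(z,w)$, define $\Op_I(F)$ by expanding $F$ in the modes $e_k\otimes e_m$ and quantizing each variable on its own factor.
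Along a subsequence, $\tr(\sigma_I\Op_I(F))$ converges for all $I$ and all smooth $F$.
By~\eqref{e:product} the limit is nonnegative when $F$ is the square of a real smooth function.
So it equals $\int F\,d\mu_I$ for a probability measure $\mu_I$.

By~\eqref{e:near} and~\eqref{e:egorov}, $\mu_I$ is stationary for the two point chain of $\Theta$, whose transition operator is $P^\ell\check P^\ell$.
By~\eqref{e:harris} and the choice of $\ell$, this operator is a strict contraction on mean zero functions, in the norm $\sup\abs F/V$.
Hence for continuous $F$, $(P^\ell\check P^\ell)^nF\to\int F$ boundedly, at every point off the diagonal.
The diagonal and its complement are both invariant.
It follows that $\mu_I$ is a multiple of Lebesgue measure plus a nonnegative measure on the diagonal.
In particular, for every real continuous $f$ with mean zero,
\begin{equation}\label{e:positive}
 \int f(z)f(w)\,d\mu_I\geq0\,.
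\end{equation}

\emph{Step 2: Mixed pairs.}
Suppose $I$ consists of one factor $\cH$ and one factor $\bar\cH$.
Then $\sigma_I$ is an operator on $\End(\cH)$, with range in the traceless matrices.
On this invariant subspace, the two cases of Lemma~\ref{l:lyapunov} give $\E\,\rho(G)^*\hat V\rho(G)\leq\frac14\hat V+2K_\ell$.
By Lemma~\ref{l:kato},
\[
 (1-\epsilon)^2\tr(\sigma_I\hat V)\leq\tfrac14\tr(\sigma_I\hat V)+2K_\ell\,,
\]
and so $\tr(\sigma_I\hat V)\leq C$.

Let $0\leq g\leq1$ be smooth and supported in the ball of radius $\eta$ about $0$, with $g(0)=1$.
For $F(z,w)=g(z-w)$, \eqref{e:weyl} shows that
\[
 \Op_I(F)W_k=\sum_m\hat g(m)W_mW_kW_m^*=g(-Jk/N)W_k\,.
\]
Thus $\Op_I(F)\leq(2\eta)^p\hat V$ once $\eta N\geq1$, and $\mu_I$ gives the diagonal mass at most $C\eta^p$.
Letting $\eta\to0$, we conclude that $\mu_I$ is Lebesgue measure.

\emph{Step 3: The contradiction.}
Fix $\theta\in(0,1]$, and let $\xi$ and $X$ be given by Lemma~\ref{l:phase}.
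Along a further subsequence $\xi$ converges to some $\xi_\infty\in\cO'$.
Put $f=f_{\xi_\infty}$, and expand $\ip{v,X^2v}$ using~\eqref{e:B}.
Every factor belongs to a mixed pair, so each of the $2r$ square terms tends to $\int f^2$.
The terms from mixed pairs tend to $-(\int f)^2=0$.
The terms from two distinct factors of the same type have nonnegative limits, by~\eqref{e:positive}.
Therefore
\[
 \liminf\ip{v,X^2v}\geq2r\int f^2\geq c_0\,.
\]
Since $\norm X\leq Cr$, the case $n=0$ of~\eqref{e:phase} gives $c_0\theta^2\leq Cr^4\theta^4$, with $C$ independent of~$\theta$.
This is false for small $\theta$.
\end{proof}

\section{All representations (Lemma~\ref{l:all})}\label{s:all}

The expectations in~\eqref{e:phase} involve at most four tensor factors at a time.
We will use Lemma~\ref{l:bounded} to replace them by their Haar values, which we compute first.
Let $\tau_\lambda$ be the normalized trace on the space of $\rho_\lambda$.
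Let $Y_1,\dots,Y_{D^2-1}$ be a basis of the traceless Hermitian matrices with $\tr(Y_iY_j)=\delta_{ij}$, and put $X_i=d\rho_\lambda(Y_i)$.
For balanced $\lambda$, the Casimir operator $\sum_iX_i^2$ is the scalar
\[
 c_\lambda=\sum_i\lambda_i^2+\sum_{i<j}(\lambda_i-\lambda_j)\,.
\]
Set $\beta=(c_\lambda/D)^{1/2}$.

\begin{lemma}\label{l:moments}
Let $\lambda$ be balanced of size $r\geq1$, let $D\geq8$, and let $B$ be traceless and Hermitian.
Then $\beta^2\geq r+4r^2/D^2$, and
\[
 \tau_\lambda(d\rho_\lambda(B)^2)\geq\beta^2\tau(B^2)\,,\qquad\tau_\lambda(d\rho_\lambda(B)^4)\leq C\beta^4\norm B^4\,.
\]
\end{lemma}

\begin{proof}
We have $\sum\lambda_i^2\geq4r^2/D$ by Cauchy--Schwarz.
As $\sum\lambda_j=0$,
\[
 \sum_{i<j}(\lambda_i-\lambda_j)=\frac12\sum_{i,j}\abs{\lambda_i-\lambda_j}\geq\frac D2\sum_i\abs{\lambda_i}=Dr\,.
\]
This proves the bound on $\beta$.
The second moment is a conjugation invariant quadratic form in $B$.
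It therefore equals $c_\lambda\tr(B^2)/(D^2-1)$, which is at least $\beta^2\tau(B^2)$.

For the fourth moment, let $\nu\in\Z^D$ be a random weight of $\rho_\lambda$, chosen according to multiplicity.
Its entries add up to zero, and its law is invariant under permutations.
Let $\mathbf b$ be the vector of eigenvalues of $B$, in a uniformly random order.
Then $\tau_\lambda(d\rho_\lambda(B)^4)=\E(\nu\cdot\mathbf b)^4$.
Using $\sum\mathbf b_i=0$ repeatedly, we find
\[
 \abs{\E\mathbf b_1^3\mathbf b_2}+\abs{\E\mathbf b_1^2\mathbf b_2\mathbf b_3}\leq\frac{C\norm B^4}D\,,\qquad
 \abs{\E\mathbf b_1\mathbf b_2\mathbf b_3\mathbf b_4}\leq\frac{C\norm B^4}{D^2}\,.
\]
Expand the fourth power, and group the terms by the number $j$ of indices that occur exactly once.
The average over $\mathbf b$ contributes at most $CD^{-j/2}\norm B^4$.
The sum over indices contributes at most $C(\sum\abs{\nu_i})^j\abs\nu^{4-j}\leq CD^{j/2}\abs\nu^4$.
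Thus
\begin{equation}\label{e:perm}
 \tau_\lambda(d\rho_\lambda(B)^4)\leq C\norm B^4\,\E\abs\nu^4\,.
\end{equation}

In the other direction, the average of $(\nu\cdot\mathbf b)^2$ over the order of $\mathbf b$ is $\abs\nu^2\tr(B^2)/(D-1)$.
By Jensen's inequality,
\[
 \tau_\lambda(d\rho_\lambda(B)^4)\geq\frac{(\tr B^2)^2}{(D-1)^2}\,\E\abs\nu^4\,.
\]
Apply this to $B=\sum g_iY_i$, where the $g_i$ are independent standard Gaussians.
Since $\E(\tr B^2)^2\geq(D^2-1)^2$, Wick's formula gives
\[
 (D+1)^2\,\E\abs\nu^4\leq\sum_{i,j}\bigl(2\tau_\lambda(X_i^2X_j^2)+\tau_\lambda(X_iX_jX_iX_j)\bigr)\leq3c_\lambda^2\,.
\]
The last step uses $\abs{\tau_\lambda(X_iX_jX_iX_j)}\leq\tau_\lambda(X_i^2X_j^2)$, as in the proof of the noncommutative Khintchine inequality~\cite{Buc01}.
Hence $\E\abs\nu^4\leq3\beta^4$, and~\eqref{e:perm} finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:all}]
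Let $\delta=\min\{\delta_1,\dots,\delta_4,1/2\}$, with $\delta_r$ from Lemma~\ref{l:bounded}.
We use the notation of Section~\ref{s:almost}, and may assume $\epsilon\leq\delta/4$.

\emph{Step 1: The marginals are spread out.}
Let $I$ be a set of $j\leq4$ factors, and let $\sigma_I^\natural$ be the Haar average of $\rho(U)\sigma_I\rho(U)^*$.
The operators on these factors form a representation isomorphic to $\cH^{j,j}$.
So, for the norm $\norm\sigma_\HS^2=\tr(\sigma^*\sigma)$, the map $\Psi$ is self adjoint, fixes the invariant operators, and has norm at most $1-\delta$ on their orthogonal complement.
Pairing Lemma~\ref{l:kato} with $\sigma_I\geq0$ gives
\[
 (1-\epsilon)^2\norm{\sigma_I}_\HS^2\leq\tr(\sigma_I\Psi\sigma_I)\leq\norm{\sigma_I^\natural}_\HS^2+(1-\delta)\norm{\sigma_I}_\HS^2\,.
\]
As $(1-\epsilon)^2\geq1-\delta/2$, we obtain $\norm{\sigma_I}_\HS^2\leq\frac2\delta\norm{\sigma_I^\natural}_\HS^2$.

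The operator $\sigma_I^\natural$ is nonnegative with trace one.
Its eigenspaces for nonzero eigenvalues are subrepresentations of the traceless tensors.
By~\eqref{e:dimension}, its eigenvalues are at most $CD^{-j}$.
Therefore $\norm{\sigma_I}_\HS\leq CD^{-j/2}$.
Any operator $T$ on these factors has $\norm T_\HS\leq D^{j/2}\norm T$, and so
\begin{equation}\label{e:marginal}
 \bigl|\tr\bigl(T(\Psi^n\sigma_I-\sigma_I^\natural)\bigr)\bigr|\leq\norm T_\HS(1-\delta)^n\norm{\sigma_I}_\HS\leq C(1-\delta)^n\norm T\,.
\end{equation}
The dimension $D$ has dropped out of this bound.

\emph{Step 2: The moments.}
Let $X=d\rho(B_\xi)$ with $\xi\in\cO'$, and let $m\in\{2,4\}$.
Then $X^m$ is a sum of $(2r)^m$ operators of bounded norm, each acting on at most four factors.
By Schur's lemma, the Haar average of $\ip{\rho(U)v,X^m\rho(U)v}$ is $\tau_\lambda(X^m)$.
Applying~\eqref{e:marginal} to each term,
\[
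 \bigl|\E\ip{v_n,X^mv_n}-\tau_\lambda(X^m)\bigr|\leq Cr^m(1-\delta)^n\,.
\]
Lemma~\ref{l:moments} gives $r/\beta\leq\min\{\sqrt r,D\}$.
By that lemma and~\eqref{e:B}, we can therefore choose $n\leq C\ln(1+\min\{r,D\})$ so that for every $\xi\in\cO'$,
\[
 \E\ip{v_n,X^2v_n}\geq\tfrac12c_0\beta^2\,,\qquad\E\ip{v_n,X^4v_n}\leq C\beta^4\,.
\]

\emph{Step 3: Conclusion.}
Apply Lemma~\ref{l:phase} with $\theta=\theta_0/\beta$, where $\theta_0\in(0,1]$.
Since $\beta^2\geq r\geq1$, we have $\theta\leq1$ and $r^2\theta^4\leq\theta_0^4$.
Thus~\eqref{e:phase} becomes
\[
 \tfrac12c_0\theta_0^2\leq C(n+1)\epsilon+C\theta_0^4\,.
\]
Taking $\theta_0$ to be a small constant gives $\epsilon\geq c/(n+1)$, as claimed.
\end{proof}

\section{The kicked Harper model}\label{s:harper}

\begin{proof}[Proof of Corollary~\ref{c:harper}]
Let $\mathscr M=(0,1)^2$, and define
\[
 h(\xi,x,y,s)=
 \begin{cases}
  -\dfrac\alpha\pi\cos2\pi(y-\xi_1)&0\leq s<\frac12\,,\\[2ex]
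  \dfrac\alpha\pi\cos2\pi(x-\xi_2)&\frac12\leq s\leq1\,.
 \end{cases}
\]
The propagator $U(\xi)$ is~\eqref{e:harper}.
The classical map is $\varphi(\xi)=S^2_{\xi_2}\circ S^1_{\xi_1}$, where
\[
 S^1_a(x,y)=(x+\alpha\sin2\pi(y-a),\,y)\,,\qquad S^2_a(x,y)=(x,\,y+\alpha\sin2\pi(x-a))\,.
\]
Assumptions~\ref{a:smooth} and~\ref{a:noise} are clear.

Blumenthal, Coti Zelati and Gvalani~\cite[Sections 4--5]{BCZG23} proved that for every $\alpha>0$ the two point chain of these maps is geometrically ergodic, with a Lyapunov function comparable to a small negative power of $\dist(z,w)$ (see also~\cite{CIS24}).
This is~\eqref{e:harris} for $P$.

For the inverse maps, note that $\varphi(\xi)^{-1}=S^1_{\xi_1+1/2}\circ S^2_{\xi_2+1/2}$.
Conjugating by the isometry $(x,y)\mapsto(y,x)$ interchanges $S^1$ and $S^2$, and turns this into a map with the same law as $\varphi(\xi)$.
Hence~\eqref{e:harris} holds for $\check P$ as well, and Theorem~\ref{t:main} applies.
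\end{proof}

\end{document}
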